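\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\title{An exact solution of the no-four-on-a-circle problem for large grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every sufficiently large $n$, we show that the largest subset of $[n]^2$ with no four points on a circle or a line has exactly $\lfloor (5n-3)/2\rfloor$ points. This matches Thiele's upper bound from 1995 and solves a problem of Erd\H os and Purdy for all large $n$. The best previous construction had $2n-o(n)$ points.
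\end{abstract}

\section{Introduction}

Dudeney's \emph{no-three-in-line problem} asks how many points can be chosen from the lattice square $[n]^2$ with no three collinear. After more than a century, the answer is only known to lie between $(\frac32-o(1))n$ \cite{Ha} and $2n$. In 1981, Erd\H os and Purdy (see \cite[F3]{guy}) posed the companion \emph{no-four-on-a-circle problem}: determine the largest size $f(n)$ of a subset of $[n]^2$ in which no four points lie on a circle or a line.

Thiele \cite{thiele1,thiele2} proved that $n/4<f(n)\le (5n-3)/2$. He also considered subsets of $[n]^d$ with no $d+2$ points on a sphere or a hyperplane, and for $d\ge3$, Suk and White \cite{SW} raised his lower bound to $n^{3/(d+1)-o(1)}$. Several improvements followed, also in the plane. Ghosal, Goenka, and Keevash \cite{GGK} obtained $f(n)\ge 7n/12$ for large $n$ by random sampling. Dong and Xu \cite{DX} gave an algebraic construction of size $n-o(n)$ in every dimension. The current record, $f(n)\ge 2n-o(n)$, is due to Ghosal, Goenka, Grebennikov, Keevash, Kwan, and Pham \cite{six}. They expect that their method can be pushed to $(2+c)n$ for some $c>0$, and they report computer experiments weakly suggesting that $f(n)/n$ has a limit strictly between $2$ and $5/2$. We show that Thiele's upper bound is in fact attained.

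\begin{theorem}\label{main}
For every sufficiently large integer $n$, we have $f(n)=\left\lfloor \frac{5n-3}{2}\right\rfloor$.
\end{theorem}

Thiele's argument shows what a construction has to achieve. To each pair $(x,y),(x',y)$ of chosen points, assign the sum $x+x'\in\{3,\dots,2n-1\}$. Two pairs with the same sum lie on a circle or a line, so these sums are distinct. A row with $k$ points has $\binom k2\ge 2k-3$ pairs, and hence $2f(n)-3n\le 2n-3$. For equality, every row must have two or three points, and every possible sum must occur exactly once. The same must hold for the columns.

We solve these two exact problems separately, by labeling the two sides of a bipartite graph almost all of whose components have bounded size. We are then free to permute the labelings of one side among isomorphic components, and we use this freedom to destroy the remaining circles. Any set of the required size has many pairs on diagonal lines, and these tend to form isosceles trapezoids. To control them, we place the components in rigid clusters inside which such pairs are already formed.

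The labelings and the clusters are the main new ingredients. From \cite{six} we take the following scheme. Lines with many lattice points become vertices of a hypergraph, a pseudorandom matching is chosen by a theorem of Ehard, Glock, and Joos \cite{EGJ}, and the few remaining bad quadruples are deleted. As in \cite{GGK,six}, quadruples other than trapezoids are handled by an estimate of Huxley and Konyagin \cite{HK}. Our labelings start from Wilson's cyclotomic method \cite{wilson}, and the last step uses the local lemma for permutations of Erd\H os and Spencer \cite{ES}.

Sections \ref{seccount} and \ref{secmatch} collect the counting and matching results that we need. The labelings are built in Section \ref{seclabel} and the clusters in Section \ref{seccluster}. We prove Theorem \ref{main} in Section \ref{secproof}, and finish with some remarks.

\section{Cyclic quadruples}\label{seccount}

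A \emph{direction} is a primitive vector $v\in\Z^2$, taken up to sign. Its \emph{height} is $h(v)=\|v\|_\infty$, and it is \emph{oblique} if it is neither horizontal nor vertical. We apply the same words to lines and to pairs of points. There are $O(h)$ directions of height $h$. The \emph{bisector} of a pair is its perpendicular bisector.

A set of four lattice points is \emph{cyclic} if it lies on a circle or a line. A cyclic quadruple is \emph{symmetric in direction $v$} if it splits into two pairs of direction $v$. In this case, the two pairs lie on the same line or have the same bisector, and we say that the quadruple has height $h(v)$. Only a rectangle has two such directions, and they have the same height. All other cyclic quadruples are \emph{asymmetric} and have height $\infty$. A \emph{conflict} is a cyclic quadruple that is not symmetric in the horizontal or the vertical direction. In the counting statements below, all quadruples have diameter at most $2n$.

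Huxley and Konyagin \cite{HK} stated the following bound in terms of the circumradius. Their proof also gives it in terms of the diameter, as noted in \cite[Section 4]{GGK}; see \cite[Lemma 5.1]{GG} for this form.

\begin{lemma}[\cite{HK,GGK}]\label{HK}
Every lattice point lies in at most $n^{76/29+o(1)}=O(n^{8/3})$ asymmetric cyclic quadruples.
\end{lemma}

We also use the standard fact that a nondegenerate ellipse or hyperbola with integer coefficients of size $n^{O(1)}$ contains at most $n^{o(1)}$ lattice points with coordinates of size $n^{O(1)}$ (complete the square and apply \cite[Lemma 3.5]{VW}). In particular, three non-collinear points lie in at most $n^{o(1)}$ cyclic quadruples.

\begin{lemma}\label{asym}
Let $q,q'$ be distinct lattice points.
\begin{enumerate}
\item[(a)] For each vector $u$, at most $n^{o(1)}$ asymmetric cyclic quadruples have the form $\{q,q',p,p+u\}$.
\item[(b)] At most $(n|q-q'|)^{5/3}n^{o(1)}$ asymmetric cyclic quadruples contain $q$ and $q'$.
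\end{enumerate}
\end{lemma}

\begin{proof}
Identify the plane with $\mathbb C$, and set $u'=q'-q$.

(a) The quadruple is cyclic exactly when the cross-ratio $(p-q)(p+u-q')/(uu')$ is real. With $\zeta=2(p-q)+u-u'$, this reads
$$\operatorname{Im}\big(\zeta^2\,\overline{uu'}\big)=(|u|^2-|u'|^2)\operatorname{Im}(u\overline{u'}).$$
If the right side is zero, then the two chords are equal in length or parallel, and the quadruple is symmetric. Otherwise $\zeta$ lies on a nondegenerate hyperbola.

(b) The map $z\mapsto(2z-q-q')\overline{u'}$ sends $q,q'$ to $(\mp a,0)$, where $a=|u'|^2$. It sends the other two points to lattice points $(x,y),(x',y')\in[-R,R]^2$, where $R=O(n|u'|)$. Since the quadruple is asymmetric, $y$ and $y'$ are distinct and nonzero, and
$$\frac{x^2+y^2-a^2}{y}=\frac{x'^2+y'^2-a^2}{y'}.$$
Let $b$ be the denominator of this fraction in lowest terms. Then $y=kb$ and $y'=k'b$, where $k\ne k'$, $k\mid x^2-a^2$, and $k'\mid x'^2-a^2$.

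Suppose that $|k|>R^{1/3}$. For each $x\neq\pm a$, there are $n^{o(1)}$ choices for $k$ and $O(R^{2/3})$ for $b$, while $x=\pm a$ gives $O(R)$ points. So there are $R^{5/3}n^{o(1)}$ choices for $(x,y)$, and then $n^{o(1)}$ for $(x',y')$. The case $|k'|>R^{1/3}$ is the same. In the remaining case, fix $k$ and $k'$ in $O(R^{2/3})$ ways. We have
$$k'x^2+kk'(k-k')b^2=kx'^2+(k'-k)a^2.$$
The right side vanishes for at most two values of $x'$, and each of them gives $O(R)$ solutions $(x,b)$. Every other value of $x'$ gives $n^{o(1)}$ solutions.
\end{proof}

Symmetric quadruples are easier to count.

\begin{observation}\label{sym}
Fix distinct lattice points $q,q'$, and set $u=q'-q$. Consider a quadruple that contains them and is symmetric in direction $v$.
\begin{enumerate}
\item[(a)] If $u\parallel v$, then the midpoint of the other two points lies on the line $qq'$ or on the bisector of $qq'$. There are $O(n^2/h(v)^2)$ such quadruples.
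\item[(b)] Otherwise, the other two points are $p$ and $p+u'$, where $|u'|=|u|$ and $p\in q+\Z v$. Moreover, $u'$ determines $v$, and $h(v)\le 2|u|$. There are at most $n^{1+o(1)}$ such quadruples in total.
\end{enumerate}
In particular, every point lies in $O(n^3/h(v)^3)$ quadruples that are symmetric in direction $v$.
\end{observation}

\begin{proof}
In (a), there are $O(n/h(v))$ choices for the sum of the other two points, and $O(n/h(v))$ for their difference. In (b), the other two points are the mirror images of $q,q'$ in a line perpendicular to $v$. Thus either $u-u'$ is a nonzero multiple of $v$, or $u'=u\perp v$. There are $n^{o(1)}$ lattice vectors of length $|u|$. The last statement follows from (a).
\end{proof}

\begin{observation}\label{slide}
Let $1\le j\le3$. Fix distinct integers $x_1,\dots,x_j$ and $4-j$ lattice points. Then there are at most two integers $y$ for which these points form a conflict with $(x_1,y),\dots,(x_j,y)$.
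\end{observation}

\begin{proof}
A conflict does not lie on a horizontal or vertical line. This rules out $j=3$. For $j=1$, it shows that the circle or line through the fixed points meets the line $x=x_1$ at most twice. For $j=2$, the conflict lies on a circle centered on the line $x=(x_1+x_2)/2$. By the definition of a conflict, this line is not the bisector of the fixed pair, so there is at most one such circle.
\end{proof}

\section{Matching theorems}\label{secmatch}

We will need the following case of a theorem of Ehard, Glock, and Joos. For a function $\phi$ on $j$-sets of edges and a set $\mathcal E$ of edges, let $\phi(\mathcal E)$ be the sum of $\phi$ over the $j$-subsets of $\mathcal E$.

\begin{theorem}[\cite{EGJ}, Theorem 1.3]\label{EGJ}
Fix $k\ge2$ and $0<\eta<1$, and let $\Delta\to\infty$. Let $\cH$ be a $k$-uniform hypergraph with at most $\Delta^{O(1)}$ edges, degrees at most $\Delta$, and codegrees at most $\Delta^{1-\eta}$. Suppose we are given at most $\Delta^{O(1)}$ nonnegative functions $\phi$, each defined on the $j$-sets of edges for some $j\le4$ and supported on matchings. Suppose that, for $1\le i\le j$, the $j$-sets containing any given $i$ edges contribute at most $\Delta^{-i-\eta}\phi(\cH)$ to $\phi(\cH)$. Then $\cH$ has a matching $\cM$ with $\phi(\cM)=(1+o(1))\phi(\cH)/\Delta^j$ for all these functions.
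\end{theorem}

It is convenient to use a weighted version. Given nonnegative edge weights $w$, the \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it.

\begin{lemma}\label{match}
Fix $k\geq 2$ and $0<\gamma<1$. Let $\cH$ be a hypergraph with at most $n^3$ nonempty edges of size at most $k$, possibly repeated. Let $w$ be a weighting in which vertices have load at most $1$ and pairs have load at most $n^{-\gamma}$. Suppose we are given at most $n^2$ multilinear polynomials $\Phi$ of degree at most $4$, with nonnegative coefficients and one variable for each edge, all of whose partial derivatives of positive order are at most $n^{-\gamma}$ at $w$. Then $\cH$ has a matching $\cM$ such that
$$\Phi(1_\cM)\le(1+o(1))\Phi(w)+o(1)$$
for each $\Phi$, and $\Phi(1_\cM)=(1+o(1))\Phi(w)+o(1)$ for each linear $\Phi$.
\end{lemma}

\begin{proof}
Set $\Delta=n^4$ and $\eta=\gamma/8$. Replace each edge $e$ by $\lfloor\Delta w(e)\rfloor$ copies, and enlarge each copy to size $k+1$ with new vertices of its own. Then add $n\Delta$ isolated edges. Let $\Phi_j$ be the part of $\Phi$ of degree $j\ge1$. Let $\phi$ assign to each matching of $j$ copies the coefficient of the corresponding monomial. Then $\phi$ has total at most $\Delta^j\Phi_j(w)$, and for $j=1$ the difference is $o(\Delta)$. The sets containing $i$ given edges contribute at most $\Delta^{j-i}n^{-\gamma}$. Let $\phi_0$ spread a total of $\Delta^j$ evenly over the $j$-sets of isolated edges. Theorem \ref{EGJ} applies to all the functions $\phi_0$ and $\phi+\phi_0$, and the lemma follows by subtraction.
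\end{proof}

The second tool is the lopsided local lemma for random permutations (see \cite{HS} for the case of several permutations).

\begin{lemma}[\cite{ES,LS,HS}]\label{LLL}
In each of several vertex-disjoint balanced complete bipartite graphs, choose a perfect matching uniformly and independently. Let $\mathcal B$ be a family of nonempty matchings in the union of the graphs, and let $p(B)$ be the probability that all edges of $B$ are chosen. Suppose that for each $B\in\mathcal B$, the sum of $p(B')$ over the members $B'\in\mathcal B$ sharing a vertex with $B$ is at most $1/4$. Then with positive probability, no member of $\mathcal B$ has all of its edges chosen.
\end{lemma}

\section{Labeling the rows and columns}\label{seclabel}

We first fix the parameters for the rest of the paper. Let $1/\rho$ be a large integer, and set
$$J=\rho^{-5},\qquad K=\rho^{-15},\qquad N=7680K.$$
The constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\rho$ unless a subscript says so, and $n$ is sufficiently large in terms of $\rho$. Choose primes $P,P'\equiv1\pmod{2N}$ with $n^\delta\le P\le2n^\delta$ and $P^2\le P'\le 2P^2$, and set $L=P^{700}$. Here $\delta>0$ is an absolute constant, so small that every factor $L^{O(1)}$ below is at most $n^{1/100}$.

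A \emph{frame} is a finite bipartite graph $G$ with no $4$-cycle in which all degrees are $2$ or $3$. The vertices of one part are called \emph{columns} and those of the other part \emph{rows}. Exchanging the two parts gives the frame $G^*$. A \emph{link} is a pair of columns with a common neighbor. A frame with $e$ edges and $r$ rows has $2e-3r$ links.

A \emph{labeling} of $G$ is an injective map $X$ from its columns to $\Z$ such that the \emph{sums} $X(c)+X(c')$ of the links $\{c,c'\}$ are distinct. If $X$ is a labeling of $G$ and $Y$ is a labeling of $G^*$, we set
$$[X,Y]=\{(X(c),Y(r)) : cr\in E(G)\}.$$
This set has $e(G)$ points, and it has no quadruple that is symmetric in the horizontal or vertical direction. So every cyclic quadruple in it is a conflict.

We use five small frames. Let $T_1$ be the Heawood graph, that is, the incidence graph of the Fano plane. Let $T_2$ be the $6$-cycle and $T_3$ the $8$-cycle. These three satisfy $T_i^*\cong T_i$. Let $T_4$ consist of two $6$-cycles and one more row, adjacent to one column of each. We call the link given by this row a \emph{bridge}. Finally, let $T_5=T_4^*$. The last line of the following table defines the numbers $\alpha_i$.
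$$\begin{array}{l|ccccc}
 &T_1&T_2&T_3&T_4&T_5\\ \hline
\text{columns}&7&3&4&6&7\\
\text{rows}&7&3&4&7&6\\
\text{edges}&21&6&8&14&14\\
\text{links}&21&3&4&7&10\\
60\alpha_i&4&5&1&1&1
\end{array}$$
Weighted by the $\alpha_i$, the numbers of columns, rows, edges, and links add up to $1$, $1$, $5/2$, and $2$.

\begin{theorem}\label{tiling}
There is a frame $G$ with $n$ columns, $n$ rows, and $\lfloor(5n-3)/2\rfloor$ edges, which is the disjoint union of a frame $G_0$ on $O(L)$ vertices and of $n_i=\alpha_in+O(L)$ copies of $T_i$ for $1\le i\le5$. Moreover, there are labelings of $G$ and $G^*$ by $[n]$ with the properties below. We call their restrictions to the copies of $T_i$ the \emph{$x$-tiles} and the \emph{$y$-tiles} of \emph{type} $i$, respectively.
\begin{enumerate}
\item[(T1)] The set $A_0$ of points given by the edges of $G_0$ contains no conflict.
\item[(T2)] The labels of each tile lie in an interval of length $O(L)$.
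\item[(T3)] For each $i$, there are $(\alpha_i+O(1/K))P$ labelings of $T_i$, pairwise incongruent modulo $P$ and with labels in $[0,L]$, called \emph{$x$-prototypes}. Call their translates by multiples of $P$ \emph{regular}. All but $O(n/K)$ of the $x$-tiles are regular, and all but $O(n/K)$ of the regular labelings with a label in $[n]$ are $x$-tiles. The same holds for $y$-tiles, with $T_i^*$ and $P'$ in place of $T_i$ and $P$.
\item[(T4)] A nonzero real polynomial of degree at most $4$ in the labels vanishes on only $O(1)$ of the $x$-prototypes of a given type. The same holds for $y$-prototypes.
\end{enumerate}
\end{theorem}

\begin{proof}
A \emph{packing} is a family of labelings, no two of which share a label or share a sum. In this proof, a tile of type $i$ is any labeling of $T_i$, and a \emph{triangle} is a tile of type $2$. We build two packings by the same procedure, one from $P$ and one from $P'$. We describe the first.

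\medskip
\noindent\emph{Step 1: a periodic packing.} Let $\Gamma$ be the subgroup of index $N$ in $\F_P^*$, and note that $-1\in\Gamma$. Weil's bound for character sums \cite[Theorem 5.41]{LN} has the following standard consequence. For fixed $k$, distinct $a_1,\dots,a_k\in\F_P$, and any cosets $C_1,\dots,C_k$ of $\Gamma$,
\begin{equation}\label{weil}
|\{z\in\F_P: z+a_j\in C_j\text{ for all }j\}|=(1+o(1))P/N^k.
\end{equation}

Let $B$ be the disjoint union of $m_i$ copies of $T_i$ for $1\le i\le 5$, where
\begin{equation}\label{mi}
(m_1,\dots,m_5)=128\big(K(4,5,1,1,1)+(1,52,-17,-17,1)\big).
\end{equation}
By the table, $B$ has $N$ columns and $2N$ links. Give each column of $B$ a parity, using every parity pattern equally often among the copies of each $T_i$. Then half of the links, and half of the bridges, have even sum. Assign the $N$ cosets of $\Gamma$ bijectively to the columns, bijectively to the even links, and bijectively to the odd links. Mark $K$ copies of $T_2$, and let $\cR$ be the union of the $3K$ cosets assigned to their columns. We choose the assignments so that each of these cosets also goes to an even bridge and to an odd bridge.

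By \eqref{weil}, we can choose $z(c)\in\F_P$ for one column after another so that each $z(c)$ lies in the coset of $c$, and $z(c)+z(c')$ lies in the coset of $\{c,c'\}$ for each link. For each $g\in\Gamma$ and each component of $B$, take a prototype in which the label of $c$ is congruent to $gz(c)$ modulo $P$ and has the parity of $c$. The translates of the prototypes by multiples of $P$ form a packing, in which every integer not divisible by $P$ occurs once as a label and once as a sum. The integers with residue in $\cR$ are labels of triangles, and they are also sums of bridges.

We may still change each label of each prototype by a multiple of $2P$. The polynomials of degree at most $4$ in the labels of $T_i$ form a space of dimension $d\le\binom{11}4=330$. Choose the prototypes of type $i$ one at a time. For every set of fewer than $d$ earlier prototypes, pick a nonzero polynomial in this space that vanishes on the set. The product of these polynomials has degree at most $4P^{330}$, so we can choose the next prototype outside its zero set, with labels in $[0,P^{332}]$. Then the evaluations at any $d$ prototypes are linearly independent, which gives (T4). For both primes, all labels of prototypes lie in $[0,L/P]$.

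Since $\cR$ is a $1/2560$ fraction of $\F_P^*$, the following statements hold for every integer $s$ and every interval $I$ of length $L$.
\begin{enumerate}
\item[(i)] There are $\Omega(L)$ integers $a\in I$ such that $a$ and $s-a$ are labels of triangles.
\item[(ii)] There are $\Omega(L)$ triangles inside $I$ having labels $a\ne b$ such that $s+a$ and $s+b$ are sums of bridges.
\end{enumerate}
Indeed, both are immediate if $P\mid s$, as $\cR=-\cR$. Otherwise, for (i), apply \eqref{weil} to the conditions $a,a-s\in\cR$. For (ii), take two columns $c,c'$ of a marked copy of $T_2$, and apply \eqref{weil} to
$$g\in\Gamma,\qquad g+s/z(c)\in z(c)^{-1}\cR,\qquad g+s/z(c')\in z(c')^{-1}\cR.$$
Each of the $K$ marked copies gives $\Omega(P/N)$ suitable prototypes, and each prototype has $\Omega(L/P)$ translates in $I$.

\medskip
\noindent\emph{Step 2: the two ends.} Keep only the tiles with all labels in $[L+1,n-L]$. Since $L$ is odd, there is a frame with columns $1,\dots,L$ whose rows have neighborhoods
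$$\{1,2\},\ \{2,3,4\},\ \{4,5,6\},\ \dots,\ \{L-3,L-2,L-1\},\ \{L-1,L\},$$
$$\{1,3\},\ \{3,5\},\ \dots,\ \{L-2,L\}.$$
Its links are the pairs at distance $1$ or $2$, so the identity is a labeling with sums $3,\dots,2L-1$. Its even columns have degree $2$. Add this labeling to the packing, together with its mirror image under $x\mapsto n+1-x$.

Call a label in $[n]$, or a sum in $[3,2n-1]$, \emph{free} if it is not currently used. There are $O(L/P)$ free sums $s<8L$, and they are all at least $2L$. For each of them, there are $\Omega(L)$ even $a\in[L/2]$ such that $s-a$ is a label of a triangle. Choose one, and join the columns labeled $a$ and $s-a$ by a new row. We can do this greedily, using each $a$ and each triangle at most once. Do the same at the other end. Now every free sum $s$ satisfies
\begin{equation}\label{inner}
4L\le s/2\le n+1-4L,
\end{equation}
and this will remain true. Let $E$ be the frame formed by the two ends and the triangles attached to them. These triangles no longer count as tiles. Let $E'$ be the corresponding frame in the second packing, and let $G_0$ be the disjoint union of $E$ and $E'^*$.

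To complete the labelings of $G_0$ and $G_0^*$, give the rows of $E$ and $E'$ independent uniform labels from $[n/3,2n/3]$. With probability $1-O(L^3/n)$, these labels and the halves of the resulting sums are at distance more than $L$ from each other. In particular, we obtain labelings of $E'^*$ and $E^*$. Every edge of $G_0$ has an endpoint with a random label. Fixing all other labels and applying Observation \ref{slide}, possibly with the coordinates exchanged, we see that four given edges form a conflict with probability $O(1/n)$. There are $O(L^4)$ such sets of edges, so we can fix an outcome in which (T1) holds as well. Add the labeling of $E'^*$ to the first packing and that of $E^*$ to the second, and delete the tiles that share a label or a sum with them.

\medskip
\noindent\emph{Step 3: the numbers of tiles.} Let $t_i\in\Z^3$ list the numbers of columns, rows, and edges of $T_i$. Modulo $t_3-t_2=(1,1,2)$, the vectors $t_1,t_4,t_5$ become $(0,0,7)$, $(0,1,2)$, $(0,-1,0)$. Hence the $t_i$ generate $\Z^3$. Since $\sum\alpha_it_i=(1,1,5/2)$, there are integers $n_i=\alpha_in+O(L)$ for which $G$ has the required numbers of columns, rows, and edges. Let $k_i$ be the current number of tiles of type $i$. Our target for $(k_1,\dots,k_5)$ is $(n_1,n_2,n_3,n_4,n_5)$ in the first packing, and $(n_1,n_2,n_3,n_5,n_4)$ in the second.

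At present, $k_i=m_in/N+o(n)$. By \eqref{mi}, each of the three quantities
$$k_1,\qquad k_5,\qquad k_0:=k_2+k_3+2k_4$$
exceeds its target by $n/(60K)+o(n)$. Delete tiles of types $1$, $5$, and $2$ until all three are on target, spreading the deletions evenly over $[10L,n-10L]$. Afterwards, every interval of length $L$ contains $O(L/K)$ free labels and halves of free sums.

\medskip
\noindent\emph{Step 4: using up the free labels and sums.} First, treat each free label $s$ as follows. Let $I=[s+10L,s+11L]$ if $s\le n/2$, and $I=[s-11L,s-10L]$ otherwise. Take a triangle with labels $a,b,c$ as in (ii). Remove the bridges with sums $s+a$ and $s+b$, which turns two tiles of type $4$ into four triangles. Then replace our triangle by the tile of type $3$ with labels $a,s,b,c$ in cyclic order. This uses the label $s$ and frees the sum $a+b$.

Next, treat each free sum $s$, except for one if $n$ is even. Take $a\in[s/2-2L,s/2-L]$ as in (i), and join the triangles containing $a$ and $s-a$ into a tile of type $4$ whose bridge has sum $s$.

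In both operations, we only use tiles of the periodic packing that are still intact. This is always possible. Indeed, each operation affects $O(1)$ tiles, all within distance $12L$ of the label or half-sum being treated. So at any time, every interval of length $L$ inside $[2L,n+1-2L]$ meets $O(L/K)$ tiles of the periodic packing that are not intact. By \eqref{inner}, these are the only intervals that matter. Each such tile spoils $O(1)$ of the $\Omega(L)$ choices in (i) or (ii), and $K$ is large.

Both operations preserve $k_0$, $k_1$, and $k_5$. The tiles use
$$7k_1+7k_5+3k_0+k_3\ \text{ labels}\qquad\text{and}\qquad 21k_1+10k_5+3k_0+k_3+k_4\ \text{ sums}.$$
At the end, the whole packing uses $n$ labels and $2\lfloor(5n-3)/2\rfloor-3n$ sums. These are the numbers of columns and links of $G$, and also of $G^*$. Hence $k_3$, $k_4$, and then $k_2$ are on target, so the two packings are labelings of $G$ and $G^*$. Properties (T2) and (T3) hold by construction.
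\end{proof}

Fix these labelings. A \emph{piece} is a set $[X,Y]$, where $X$ is an $x$-tile and $Y$ is a $y$-tile of the same type. Any point of a piece determines both of its tiles, so distinct pieces are disjoint from each other and from $A_0$. Every type-preserving bijection between the $x$-tiles and the $y$-tiles gives a family of pieces which, together with $A_0$, has $\lfloor(5n-3)/2\rfloor$ points. It remains to find a bijection that creates no conflict.

Call a piece \emph{good} if it contains no conflict, no oblique pair of height at most $K$, and no three points on an oblique line.

\begin{lemma}\label{good}
Every tile belongs to $O(n/K)$ pieces that are not good.
\end{lemma}

\begin{proof}
Fix an $x$-tile $X$; the argument for a $y$-tile is the same. Four points are cyclic exactly when the determinant with rows $(1,x,y,x^2+y^2)$ vanishes. For four given edges, this determinant is a polynomial of degree at most $4$ in the labels of $Y$. It is nonzero by Observation \ref{slide}. Each of the other $O(K^2)$ ways to fail is a nontrivial linear equation in the labels of $Y$. All these conditions are invariant under translating $Y$. By (T4), they hold for $o(n)$ regular tiles $Y$, and there are $O(n/K)$ other tiles.
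\end{proof}

\section{Clusters}\label{seccluster}

Call a direction \emph{short} if it is oblique and has height at most $2$. The six short directions form three perpendicular pairs:
$$(1,1),\,(1,-1);\qquad (1,2),\,(2,-1);\qquad (2,1),\,(1,-2).$$
We begin by setting aside a part of the grid for the last step of the proof.

\begin{lemma}\label{cells}
There are absolute constants $M$ and $D\ge0.99M$, a permutation $\sigma$ of $\{0,\dots,M-1\}$, and a $D$-regular bipartite graph between two copies of this set, such that
$$|\langle v,(a,b)-(c,\sigma(c))\rangle|\ge4$$
for every edge $(a,b)$, every $c$, and every short direction $v$.
\end{lemma}

\begin{proof}
Let $v_0,\dots,v_5$ be the short directions, and let $M=m^6$ for a large prime $m$. Write $c$ in base $m$, and let $\sigma$ replace the $k$th digit $c_k$ by the digit $c_k'$ with $\langle v_k,(c_k,c_k')\rangle\equiv0\pmod m$. In the sum $\langle v_k,(c,\sigma(c))\rangle=\sum_j\langle v_k,(c_j,c_j')\rangle m^j$, the $k$th term takes $O(1)$ values and each other term takes $O(m)$ values. So the pairs $(a,b)$ that violate the inequality form a bipartite graph of maximum degree at most $\Delta=O(m^5)$. Take $m$ so large that $\Delta\le M/200$, and set $D=M-2\Delta$.

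By the max-flow min-cut theorem, the remaining pairs contain a spanning $D$-regular graph if there are at least $D(s+t-M)$ of them between any $s$ vertices on one side and any $t\ge s$ vertices on the other. There are at least $s(t-\Delta)$ of them, and
$$s(t-\Delta)-D(s+t-M)=(M-s-2\Delta)(M-t)+s\Delta.$$
This is nonnegative if $M-s\ge2\Delta$, and otherwise it is at least $-\Delta^2+s\Delta\ge0$.
\end{proof}

Cut $(0,n]$ into $M$ equal intervals, called \emph{strips} and numbered $0,\dots,M-1$. A tile belongs to the strip containing its smallest label. The piece $[X,Y]$ belongs to the \emph{cell} $(a,b)$ if $X$ and $Y$ belong to strips $a$ and $b$. The cells $(c,\sigma(c))$ are \emph{reserved}, and the edges of the graph in Lemma \ref{cells} are the \emph{active} cells. Since $\|v\|_1\le3$ for every short direction $v$, and pieces have diameter $o(n)$, we have the following.
\begin{equation}\label{apart}
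\text{No line of short direction meets both a piece in a reserved cell and a piece in an active cell.}
\end{equation}

We now define the clusters. Choose a type $i$, and a number $\kappa_v\in\{1,3\}$ for each short direction $v$. For each perpendicular pair $v,v'$ of short directions, take a bipartite graph with parts $V_v$ and $V_{v'}$, in which the vertices of $V_{v'}$ have degree $\kappa_v$ and those of $V_v$ have degree $\kappa_{v'}$. We use a single edge, $K_{1,3}$, or the Heawood graph. Along with these three \emph{auxiliary} graphs, take $T_i$, with its columns as $V_{(1,0)}$ and its rows as $V_{(0,1)}$.

A \emph{site} is a choice of one edge from each of the four graphs. It has one vertex $a_v\in V_v$ for each of the eight directions $v$. If every vertex $a$ is given a label $t(a)$, then the site gives the point
$$\sum_v t(a_v)\,v.$$

\begin{lemma}\label{sites}
Regard all labels as variables.
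\begin{enumerate}
\item[(a)] The difference of two distinct sites is always parallel to $v$ if and only if $v$ is one of the eight directions and the sites differ only in $a_v$.
\item[(b)] If three distinct sites are always collinear, then they differ only in $a_v$, for some $v$.
\item[(c)] For four distinct sites, the determinant with rows $(1,x,y,x^2+y^2)$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the eight directions are distinct and have separate variables. In (b), some vertex, say in $V_v$, belongs to exactly one of the three sites. Changing its label moves one point in direction $v$ and fixes the others. So for generic labels the common line has direction $v$, and (a) applies.

For (c), suppose that the determinant is identically zero. If a vertex of $V_v$ belongs to exactly one of the four sites, then the same argument shows that all four differ only in $a_v$. This is impossible, as all degrees are at most $3$. Hence each $a_v$ is either constant on the four sites or splits them into two pairs. Since the sites are distinct, there are two directions $v,v'$ that split them in different ways. Give label $1$ to one of the two relevant vertices of $V_v$ and to one of the two in $V_{v'}$, and label $0$ to all other vertices. The four points become $0,v,v',v+v'$. A cyclic parallelogram is a rectangle, so $v\perp v'$. But then the four sites give a $4$-cycle between $V_v$ and $V_{v'}$, a contradiction.
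\end{proof}

A \emph{shape} consists of $i$ and $\kappa$, an $x$-prototype $X$ and a $y$-prototype $Y$ of type $i$ as the labels on $T_i$, and labels from $\{PP',2PP',\dots,P^4\cdot PP'\}$ on the auxiliary graphs. A \emph{cluster} $F$ is a shape together with a vector $\tau\in P\Z\times P'\Z$, and its points are those of the shape translated by $\tau$. They lie within distance $O(L)$ of $\tau$. Let $\nu(F)$ be the product of the numbers of edges of the auxiliary graphs. Then $F$ is a union of $\nu(F)$ sets $[X',Y']$ with $X'$ and $Y'$ regular, which we call its \emph{parts}.

Each of the following conditions is the vanishing of a polynomial of degree at most $4$ in the labels: the difference of two given sites is parallel to a given direction of height at most $K$; three given sites are collinear; four given sites are cyclic. Call a shape \emph{generic} if it satisfies only those conditions that hold identically. Choose $X$, then $Y$, and then the auxiliary labels at random. By (T4) and the Schwartz--Zippel lemma, a nonzero polynomial of degree at most $4$ vanishes with probability $O(1/P)$. So for each $i$ and $\kappa$, all but an $O(K^2/P)$ fraction of the shapes are generic.

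A cluster is \emph{admissible} if its shape is generic and all of its parts are pieces in active cells. By Lemma \ref{sites}, an admissible cluster has no cyclic quadruple, and no two of its parts share a tile. Set $\kappa_v=1$ if $h(v)\ge3$. Then a line of oblique direction $v$ with $h(v)\le K$ contains either none or exactly $\kappa_v$ of its points.

Next, we give weights to the clusters. For a short direction $v$ and a point $z\in\mathbb R^2$, define a number $\theta_v(z)\in[0,1]$ as follows. If $h(v)=2$, let $\theta_v(z)=1/2$. If $h(v)=1$, let $\lambda n$ be the length of the interval $\{s: z+sv\in[0,n]^2\}$, and let $\theta_v(z)=\theta(\lambda)$, where
$$\theta(\lambda)=\frac32\Big(1-\frac{0.38}{\lambda}\Big)\ \text{ for }\lambda\ge0.38,\qquad \theta(\lambda)=0\ \text{ otherwise}.$$
For $h(v)\ge3$, set $\theta_v=0$. These functions change by $o(1)$ over distances $O(L)$. Given $\tau$, choose the $\kappa_v$ independently, with $\kappa_v=3$ having probability $\theta_v(\tau)$, and then choose the auxiliary labels uniformly. Let $\pi(F)$ be the probability of obtaining the values used in $F$. With $C$ a large absolute constant, set
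$$w(F)=\omega_i\,\frac{\pi(F)}{\nu(F)},\qquad\text{where}\qquad\omega_i=\Big(1-\frac CK\Big)\frac{M}{D\alpha_in}.$$

Let $\cH$ be the following hypergraph. Its vertices are the tiles, the oblique lines of height at most $K$, and a second copy of each line of short direction. Each admissible cluster $F$ gives an edge of weight $w(F)$. This edge consists of the tiles of $F$, the oblique lines of height at most $K$ that meet $F$, and the second copies of the bisectors of the pairs of short direction in $F$. We discard isolated vertices. There are at most $n^2L^{O(1)}\le n^3$ edges, each of size $O(K^2)$.

\begin{lemma}\label{loads}
The weights have the following properties.
\begin{enumerate}
\item[(a)] The admissible clusters containing a given point have total weight $O(1/n)$.
\item[(b)] Fix a type $i$ and an active cell, and let $c(F)$ be the number of parts of $F$ of this type in this cell. Then $\sum_{F\in\cH}c(F)w(F)=\alpha_in/(DM)+O(n/K)$.
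\item[(c)] Every vertex of $\cH$ has load at most $1$.
\item[(d)] Every pair of vertices of $\cH$ has load $O_K(1/P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the moment, consider all clusters, admissible or not. Let $X',Y'$ be regular of type $i$. For each choice of $\kappa$ and of the auxiliary labels, there are $\nu(F)$ ways to make $[X',Y']$ a part of a cluster $F$, and the corresponding vectors $\tau$ are within distance $O(L)$ of each other. So $[X',Y']$ receives total weight $(1+o(1))\omega_i$. This proves (a). A regular tile lies in at most $(\alpha_i+O(1/K))Dn/M$ such sets in active cells, so its load is at most $1$ if $C$ is large.

A cell contains $(\alpha_i+O(1/K))^2n^2/M^2$ such sets, which gives the main term in (b). We lose $o(n)$ to shapes that are not generic and to clusters near the boundary of the cell. By (T3), we lose $O(n/K)$ to clusters that use a regular labeling which is not a tile. This proves (b).

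Now let $\ell=\{z+su:s\in\mathbb R\}$ be a line of oblique direction $u$ with $h(u)\le K$. Fix a shape, and let $p$ be one of its points or the midpoint of two of them. Since $P$ and $P'$ are distinct primes larger than $K$, the vectors $\tau\in P\Z\times P'\Z$ with $p+\tau\in\ell$ differ by multiples of $PP'u$. Hence a sum over these $\tau$ is bounded by $1/(PP')$ times the corresponding integral along $\ell$, up to a negligible error. There are $(\alpha_i^2+O(1/K))PP'$ pairs of prototypes of type $i$. An admissible cluster has $e(T_i)\nu(F)$ points, and it has the same number of pairs of short direction $v$ if $\kappa_v=3$. Moreover,
$$\sum_i(\alpha_i^2+O(1/K))\,\omega_i\,e(T_i)\le\frac{2.5}{0.99\,n}+O\Big(\frac1{Kn}\Big)\le\frac{2.6}n.$$
When we sum over the points $p$, an admissible cluster that meets $\ell$ is counted $\kappa_u$ times, and $1/\kappa_u$ has mean $1-\frac23\theta_u$. Therefore the load of $\ell$ is at most
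$$\frac{2.6}n\int\Big(1-\frac23\theta_u(z+su)\Big)\,ds+o(1).$$
If $u$ is short and $v\perp u$, then summing over midpoints shows that the second copy of $\ell$ has load at most
$$\frac{2.6}n\int\theta_v(z+su)\,ds+o(1).$$
Both integrals are over $\{s:z+su\in[0,n]^2\}$, an interval of length at most $n/h(u)$. If $h(u)\ge3$, the first is at most $n/3$. If $h(u)=2$, they are at most $n/3$ and $n/4$. If $h(u)=1$, the first equals $n\lambda(1-\frac23\theta(\lambda))\le0.38n$. In the second, the value of $\lambda$ for the direction $v$ is $\max\{0,1-2|s-s_0|/n\}$ for some $s_0$. So this integral is at most
$$n\int_0^1\theta(\lambda)\,d\lambda=\frac32(0.62+0.38\ln0.38)\,n<0.38n.$$
Since $2.6\cdot0.38<1$, this proves (c).

For (d), think of a tile as the vertical or horizontal line at its smallest label. If two vertices are not parallel, then any cluster containing both lies within distance $O_K(L)$ of their intersection. By (a), their load is $O_K(L^2/n)$. Two $x$-tiles of a cluster are translates of each other by a nonzero linear form in the auxiliary labels. This form takes a prescribed value with probability at most $P^{-4}$, so their load is $O(P^{-4})$. The same holds for two $y$-tiles.

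Finally, consider two distinct parallel oblique vertices of a cluster. Their positions relative to $\tau$ are linear forms in the labels, and these forms are different. This is clear for two lines or two bisectors. For a line and a bisector perpendicular to $v$, the first form involves one label from $V_v$ and the second involves two. So the difference of the two forms takes a prescribed value for an $O(1/P)$ fraction of the shapes with given $i$ and $\kappa$. Restricting the above computation to these shapes gives load $O(1/P)$.
\end{proof}

In the rest of this section, we estimate how often clusters and pieces create conflicts. For a nonempty set $g$ of at most four points, let $\mu_0(g)=1/n$ if $g$ lies in a good piece, and $\mu_0(g)=0$ otherwise. Set
$$\mu(g)=\mu_0(g)+\sum_{F\in\cH,\ F\supseteq g}w(F).$$

\begin{lemma}\label{mu}
The function $\mu$ has the following properties.
\begin{enumerate}
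\item[(a)] For every point $p$, we have $\sum_{g\ni p}\mu(g)=O(1/n)$.
\item[(b)] If $\mu(g)>0$, then $g$ has diameter $O(L)$, is not a conflict, has no pair of height between $3$ and $K$, and has no three points on a line of height at least $3$.
\item[(c)] Fix two points $q,q'$. The sum of $\mu(\{p,p'\})$, over the pairs that form with $q,q'$ a symmetric conflict of height at least $3$, is $O(1/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Lemmas \ref{sites} and \ref{loads} and the definitions. For (c), set $u=q'-q$ and $u'=p'-p=(u_1',u_2')$. By Observation \ref{sym}, either $u'\parallel u$ and this direction has height at least $3$, or $|u'|=|u|$. So either coordinate of $u'$ leaves $O(1)$ choices for $u'$. Given $u'$, the point $p$ lies on one of $O(1)$ oblique lines.

First, consider the pairs that lie in a piece. Either tile of the piece leaves $O(1)$ choices for one coordinate of $p$ and of $u'$, and hence $O(1)$ choices for the pair. So the tiles that are not regular account for $O(n/K)$ pairs. If both tiles are regular, then there are $O(P)$ possible values of $u_1'$, and hence of $u_2'$. By (T4), each nonzero value of $u_2'$ occurs in $O(1)$ $y$-prototypes, so these values account for $O(Pn/P')=O(n/P)$ pairs. If $u_2'=0$, then $u_1'=\pm|u|$, and this occurs in $O(n/P)$ regular $x$-tiles. In total there are $O(n/K)$ pairs, and by (a) they contribute $O(1/K)$.

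Next, consider two sites in different parts of a cluster. Changing a suitable auxiliary label moves $u'$ along a line of short direction, so at most three values of this label are possible. Hence only an $O(P^{-4})$ fraction of the choices of auxiliary labels is possible. There are $O(PP')=O(P^3)$ pairs of prototypes, and for each shape there are $O(n)$ possible vectors $\tau$. Since $\omega_i=O(1/n)$, these pairs contribute $O(1/P)$.
\end{proof}

A \emph{pattern} consists of a conflict $Q\subset[n]^2$, a proper subset $Z\subset Q$ called its \emph{root}, and a partition of $Q\setminus Z$ into \emph{groups}. Its height is the height of $Q$, and its weight is the product of $\mu(g)$ over its groups. We say that the pattern \emph{meets} a line if one of its groups does.

\begin{lemma}\label{patterns}
Fix a horizontal or vertical line $\ell$, and consider the patterns that meet $\ell$.
\begin{enumerate}
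\item[(a)] Those with a given nonempty root have total weight at most $n^{-1/4}$.
\item[(b)] For $2\le H\le K$, those with empty root, four groups, and height greater than $H$ have total weight $O(1/H)$.
\item[(c)] Those with empty root, fewer than four groups, and height at least $3$ have total weight $O(1/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We only count patterns of positive weight. Let $k$ be the number of groups. Each pattern has weight $O(n^{-k})$, and there are $L^{O(1)}$ ways to choose the differences within the groups.

(a) It suffices to show that there are at most $n^{k-1/3+o(1)}L^{O(1)}$ patterns. Let $p\in\ell$ be a point of a group.

\medskip
\noindent\emph{Case 1.} Suppose that all groups are single points. If $k=1$, there are at most two choices for $p$. If $k=2$ and $Q$ lies on a circle, there are $n$ choices for $p$ and $n^{o(1)}$ for the last point. If $k=2$ and $Q$ lies on a line, then $p$ is determined, and there are at most $n$ choices for the last point. Let $k=3$ and $Z=\{q\}$. Lemma \ref{HK} covers the asymmetric conflicts. An oblique direction $v$ parallel to $p-q$ determines $p$. So by Observation \ref{sym}, the number of symmetric conflicts is at most $\sum_{h(v)\le n}O(n^2/h(v)^2)+n\cdot n^{1+o(1)}=n^{2+o(1)}$.

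\medskip
\noindent\emph{Case 2.} Suppose that some group has at least two points, so that $k\le2$, and that $Q$ is asymmetric. Fix the differences within the groups. If $k=1$, there are $n^{o(1)}$ patterns, by Lemma \ref{asym}(a) for a group of size two and by the bound for circles for a group of size three. If $k=2$, Lemma \ref{asym}(b) gives at most $(nL)^{5/3}n^{o(1)}$ patterns up to translation, and $Z$ fixes the translation.

\medskip
\noindent\emph{Case 3.} Suppose that some group has at least two points, and that $Q$ is symmetric in direction $v$. By Observation \ref{sym}, we have $h(v)=O(L)$. We can number the points of $Q$ so that they solve the linear system
$$z_1-z_2\in\mathbb Rv,\qquad z_3-z_4\in\mathbb Rv,\qquad z_1+z_2-z_3-z_4\in\mathbb Rv',$$
where $v'$ is equal or perpendicular to $v$, and $z_1\in Z$. Fix $v$, $v'$, the role of each $z_j$ in the pattern, and the differences within the groups. The difference $(d_1,d_2,d_3,d_4)$ of two solutions is again a solution. It is zero on $Z$, equal to a vector $e$ parallel to $\ell$ on the group of $p$, and equal to a vector $e'$ on the other group, if there is one.

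If $k=1$ or $e'=0$, then $e=0$. Indeed, $v$ and $v'$ are oblique, so the system forces $d_1=d_2=d_3=d_4$. Hence there is at most one solution if $k=1$, and $e'$ determines $e$ if $k=2$. Let $k=2$. If $z_2$ is in the other group, then $e'\in\mathbb Rv$. If $z_2$ is in the group of $p$, then $e=0$, and the third condition gives $e'\in\mathbb Rv'$. So there are $O(n^{k-1})$ solutions. This completes the proof of (a).

\medskip
For (b) and (c), note that $k\ge2$ by Lemma \ref{mu}(b), and that every pattern has $O(n)$ translates meeting $\ell$. By Lemmas \ref{HK} and \ref{asym} and the bound for circles, there are at most $n^{k-4/3+o(1)}L^{O(1)}$ asymmetric patterns up to translation. Their total weight is $o(1)$. So let $Q$ be symmetric in a direction $v$ with $h(v)\ge3$. By Observation \ref{sym}, the weight in (b) is $O(\sum_{h(v)>H}h(v)^{-3})=O(1/H)$.

In (c), suppose first that the groups have sizes $3$ and $1$. By Lemma \ref{mu}(b), $Q$ lies on a circle. So there are $L^{O(1)}n^{o(1)}$ patterns up to translation, and their total weight is $o(1)$. Next, suppose that the sizes are $2$ and $2$. The groups meeting $\ell$ have total weight $O(1)$, so Lemma \ref{mu}(c) gives $O(1/K)$.

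Finally, suppose that there is one group $\{q,q'\}$ and two single points. If $q'-q$ is not parallel to $v$, then Observation \ref{sym}(b) gives $L^{O(1)}n^{1+o(1)}$ patterns up to translation, with total weight $o(1)$. So let $q'-q$ be parallel to $v$. Then $h(v)>K$ by Lemma \ref{mu}(b). If $\{q,q'\}$ meets $\ell$, Observation \ref{sym}(a) gives total weight $O(1/K^2)$.

Otherwise, one of the single points, say $p$, lies on $\ell$. All groups together have weight $O(n)$, so it suffices to show that $\{q,q'\}$ has $O(n/K)$ such completions. If $Q$ is collinear, then $p$ is determined and there are $O(n/K)$ choices for the last point. If not, the last point is the mirror image
$$p-\frac{\langle 2p-q-q',v\rangle}{|v|^2}\,v.$$
This is a lattice point only if $|v|^2$ divides $\langle2p-q-q',v\rangle$. Both coordinates of $v$ are coprime to $|v|^2$, so there are $O(n/|v|^2+1)$ such points $p\in\ell$.
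\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

The argument has two stages. First, a matching in $\cH$ pairs up all but $O(n/K)$ of the tiles, using only active cells. Then we undo a random $\rho$ fraction of this pairing, and match all unpaired tiles inside the reserved cells by the local lemma.

Let $A_1\subset[n]^2$. A \emph{$j$-obstruction} for $A_1$ is a set of $j\geq1$ good pieces in reserved cells, no two sharing a tile, such that some conflict meets each of these pieces and has its remaining points in $A_1$. We call such a conflict a \emph{witness}. Note that $j\le4$.

\begin{lemma}\label{approx}
There is a set $\cP$ of pieces in active cells, no two sharing a tile, such that the union $A_1$ of $A_0$ and these pieces has the following properties.
\begin{enumerate}
\item[(a)] $A_1$ contains no cyclic quadruple.
\item[(b)] Each active cell contains $\alpha_in/(DM)+O(n/K)$ pieces of $\cP$ of type $i$. In particular, $\cP$ uses all but $O(n/K)$ tiles.
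\item[(c)] For $H\in\{2,J\}$, every tile is used by $O(n^j/H)$ $j$-obstructions that have a witness of height greater than $H$.
\item[(d)] Every tile is used by $O(n/K)$ $1$-obstructions.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H\in\{2,J,K\}$, let $\mathcal Q_H$ be the set of patterns whose root is a subset of $A_0$ and which satisfy at least one of the following: the root is nonempty; the height is greater than $H$; the height is at least $3$ and there are fewer than four groups. Introduce a variable $\xi_F$ for each admissible cluster $F$, and set $\mu_\xi(g)=\mu_0(g)+\sum_{F\supseteq g}\xi_F$. For each of the $2n$ horizontal and vertical lines $\ell$ of the grid, define
$$\Phi_{\ell,H}(\xi)=\sum_{\mathcal Q_H}\ \sum_{g_0:\,g_0\cap\ell\ne\emptyset}\mu_0(g_0)\prod_{g\ne g_0}\mu_\xi(g),\qquad\text{and let}\qquad\Psi(\xi)=\frac1n\sum_{\mathcal Q_K}\ \prod_g\mu_\xi(g).$$
Here $g_0$ and $g$ range over the groups of the pattern, and we delete all monomials with a repeated variable. There are $O(L^3)$ possible roots. So Lemma \ref{patterns} gives $\Phi_{\ell,H}(w)=O(1/H)$ and, after summing over the $n$ vertical lines, $\Psi(w)=O(1/K)$.

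Differentiating with respect to $\xi_{F_1},\dots,\xi_{F_i}$ selects one group inside each of these clusters and removes its factor. Move the selected groups into the root. This gives one of $O(L^3)$ nonempty subsets of $A_0\cup F_1\cup\dots\cup F_i$, and each resulting pattern arises $O(1)$ times. In $\Phi_{\ell,H}$, the group $g_0$ remains, so Lemma \ref{patterns}(a) bounds the derivative at $w$ by $O(L^3n^{-1/4})$. The same bound holds for $\Psi$, where we again sum over the vertical lines, and where the terms with no remaining group contribute $O(L^3/n)$.

By Lemma \ref{loads}, we can apply Lemma \ref{match} to $\cH$ with $\gamma=\delta/2$. We use these polynomials and the linear polynomials $\frac1n\sum c(F)\xi_F$ from Lemma \ref{loads}(b). Let $\cM$ be the resulting matching, and let $S$ be the union of its clusters.

An oblique line of height at most $K$ meets at most one cluster of $\cM$. So $S$ has no pair of height between $3$ and $K$. Moreover, two pairs of short direction in $S$ that have the same line or the same bisector lie in a single cluster, and a cluster contains no conflict. Hence all conflicts in $S$ have height greater than $K$.

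Every conflict $Q\subset A_0\cup S$ meets $S$ by (T1). It therefore gives a pattern in $\mathcal Q_K$, whose root is $Q\cap A_0$ and whose groups are its intersections with the clusters of $\cM$. So there are at most $n\Psi(1_\cM)=O(n/K)$ such conflicts. Take all parts of the clusters of $\cM$, and for each conflict delete one piece that meets it. The remaining set $\cP$ satisfies (a) and (b).

Now consider a $j$-obstruction that uses a given tile, and a witness $Q$. Form the pattern with root $Q\cap A_0$ whose groups are the intersections of $Q$ with the $j$ pieces and with the clusters of $\cM$. Different obstructions give different patterns. If the pattern lies in $\mathcal Q_H$, then it contributes at least $n^{-j}$ to $\Phi_{\ell,H}(1_\cM)$, for one of the at most seven lines $\ell$ given by the labels of the tile. This proves (c).

For (d), it suffices to show that the pattern of a $1$-obstruction always lies in $\mathcal Q_K$. Suppose that its root is empty, and that $Q$ splits into two pairs of direction $v$ with $h(v)\le K$. One of the pairs meets the piece. Since the piece is good, the other point of this pair lies in $S$, and so $h(v)\ge3$ by \eqref{apart}. Then the second pair cannot lie inside $S$. Hence the piece contains two points of $Q$, and there are fewer than four groups.
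\end{proof}

Fix $\cP$ and $A_1$ as in Lemma \ref{approx}. Witnesses of small height can be counted directly.

\begin{lemma}\label{rigid}
Fix an oblique direction $v$, a set of $j$ $x$-tiles, and one $y$-tile. Then only $O(1)$ $j$-obstructions use all of these tiles and have a witness that is symmetric in direction $v$. The same holds with $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
A witness determines its obstruction, so we count witnesses. Let $U$ be the union of $A_1$ and the $O(1)$ vertical lines given by the $x$-tiles. The witness lies in $U$, and every non-vertical line contains $O(1)$ points of $U$. There are $O(1)$ choices for the piece using the given $y$-tile, and hence for a point $p$ of the witness in that piece. There are then $O(1)$ choices for the other points of the witness on the line $p+\mathbb Rv$. This settles the collinear case.

Otherwise, we have determined one of the two pairs, and the other pair has the same oblique bisector. At most one pair in $A_1$ has this bisector, by Lemma \ref{approx}(a). If a point of the other pair lies on one of our vertical lines, then the second point lies on the mirror image of that line. This image is not vertical, so again there are $O(1)$ choices.
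\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound was proved in the introduction. For the lower bound, we construct a type-preserving bijection between the $x$-tiles and the $y$-tiles that creates no conflict.

Call an obstruction \emph{low} if it has a witness of height at most $J$. We record two bounds.
\begin{enumerate}
\item[(O1)] Every tile is used by $O(n^j)$ $j$-obstructions.
\item[(O2)] Any two tiles are used together by $O(J^2n^{j-1})$ low $j$-obstructions.
\end{enumerate}
The first follows from Lemma \ref{approx}(c) with $H=2$ and from Lemma \ref{rigid} for the six short directions. The second follows from Lemma \ref{rigid}, as there are $O(J^2)$ directions and it remains to choose $j-1$ tiles.

Select each piece of $\cP$ independently with probability $\rho$, and call the tiles of the selected pieces \emph{selected}. For a tile $X$ and $2\le j\le4$, let $W_j(X)$ be the number of low $j$-obstructions that use $X$ and whose other tiles are all selected. We claim that with probability $1-o(1)$,
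\begin{equation}\label{W}
W_j(X)=O(\rho^{j+1}n^j)\qquad\text{for all $X$ and $j$}.
\end{equation}
By symmetry, let $X$ be an $x$-tile. Consider first the low obstructions using $X$ in which some $x$-tile and some $y$-tile form a piece of $\cP$. For these, the $x$-tiles leave $O(1)$ choices for one of the $y$-tiles, so Lemma \ref{rigid} shows that there are $O(J^2n^{j-1})$ of them. Any other obstruction is counted only if $2j-1\ge j+1$ particular pieces are selected. By (O1), we have $\mathbb E[W_j(X)]=O(\rho^{j+1}n^j)$. By (O2), each of the $O(n)$ random choices changes $W_j(X)$ by $O(J^2n^{j-1})$. The bounded differences inequality \cite{mcd} now shows that $W_j(X)$ exceeds its mean by $\rho^{j+1}n^j$ with probability $e^{-\Omega_\rho(n)}$, and \eqref{W} follows from the union bound.

Fix an outcome in which \eqref{W} holds, and in which each active cell contains $\rho\alpha_in/(DM)+O(n/K)$ selected pieces of each type $i$. Remove the selected pieces, and call a tile \emph{open} if it is not used by a remaining piece of $\cP$. Each strip now has $\rho\alpha_in/M+O(n/K)$ open $x$-tiles of type $i$, and the same estimate holds for $y$-tiles.

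Next, we balance these numbers. Fix a type, and let $d(a)$ be the number of open $x$-tiles of this type in strip $a$ minus the number of open $y$-tiles of this type in strip $\sigma(a)$. Then $d(a)=O(n/K)$ and $\sum_ad(a)=0$. Suppose that $d(a)<0<d(b)$. Since $D>M/2$, there is a $c$ such that the cells $(a,\sigma(c))$ and $(c,\sigma(b))$ are both active. Removing one piece of our type from each of them increases $d(a)$ by one, decreases $d(b)$ by one, and leaves the other values unchanged. Each active cell has $\Omega(n)$ remaining pieces of each type. So after $O(n/K)$ further removals, all differences are zero for all types. Only $O(n/K)$ open tiles are not selected.

For each type and each $a$, form the complete bipartite graph between the open $x$-tiles of this type in strip $a$ and the open $y$-tiles of this type in strip $\sigma(a)$. These graphs are balanced, their sides have size $\Omega(\rho n)$, and their edges are pieces in reserved cells. Let $\mathcal B$ consist of the single edges that are not good pieces, and of all obstructions for $A_1$ formed by edges of these graphs.

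Fix an open tile $X$. By Lemmas \ref{good} and \ref{approx}(d), it is used by $O(n/K)=O(\rho^2n)$ members of $\mathcal B$ of size $1$. A member of size $j\ge2$ that uses $X$ is not low, or is counted by $W_j(X)$, or is low and uses another open tile that is not selected. By Lemma \ref{approx}(c), \eqref{W}, and (O2), the number of such members is
$$O(n^j/J)+O(\rho^{j+1}n^j)+O(J^2n^j/K)=O(\rho^{j+1}n^j),$$
since $1/J=J^2/K=\rho^5$ and $j\le4$. In random perfect matchings, a given set of $j$ edges is chosen with probability $O((\rho n)^{-j})$. So the probabilities of the members of $\mathcal B$ using $X$ add up to $O(\rho)$. Each member uses at most eight tiles. Hence, for $\rho$ sufficiently small, Lemma \ref{LLL} gives perfect matchings that contain no member of $\mathcal B$.

Let $A$ be the union of $A_0$, the remaining pieces of $\cP$, and the new pieces given by these matchings. Every tile is used exactly once. Therefore $|A|=\lfloor(5n-3)/2\rfloor$, and every cyclic quadruple in $A$ is a conflict. A conflict in $A$ cannot lie inside $A_1$, so the new pieces that it meets would form a member of $\mathcal B$. Thus no four points of $A$ lie on a circle or a line.
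\end{proof}

\section{Concluding remarks}

Suk and White \cite{SW} also ask what happens when spheres are forbidden but hyperplanes are not. In the plane, the answer does not change.

\begin{theorem}
For every sufficiently large $n$, the largest subset of $[n]^2$ with no four points on a circle, but with any number of points allowed on a line, has size $\lfloor(5n-3)/2\rfloor$.
\end{theorem}

\begin{proof}
The lower bound follows from Theorem \ref{main}, and Thiele's upper bound still applies. Indeed, the pairs in a row with $k$ points have at least $2k-3$ distinct sums, and two pairs with the same sum in different rows lie on a circle.
\end{proof}

Our proof requires $n$ to be extremely large, and we have not computed a threshold. Some restriction is needed. For $n=3$, a set of six points meeting Thiele's bound would be the complement of a permutation matrix, and each such set contains an isosceles trapezoid. It would be interesting to know from which $n$ onward the formula holds.

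Every extremal set for Theorem \ref{main} has about $n/2$ rows with three points. Thiele also studied sets with no four points on a circle and no \emph{three} on a line. Our method does not apply to that problem, or to the no-three-in-line problem. As explained in \cite{six}, collinear triples are not concentrated in directions of small height: the convergent sum $\sum_vh(v)^{-3}$ in Lemma \ref{patterns} would be replaced by the divergent sum $\sum_vh(v)^{-2}$.

\end{document}
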